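# Orbital stability of arbitrary solutions of the cubic NLS in 1-d

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which $L^2$ solutions of the focusing cubic NLS and of the focusing complex mKdV equation on the line are orbitally stable, the orbit being the isospectral set of the Lax operator. A solution is stable if and only if its transmission coefficient has no singular inner factor. No smallness, decay or genericity is assumed. The radiation may be large, and there may be infinitely many solitons, of any multiplicities and speeds.

## 1. Introduction

We study complex valued solutions on the line of the focusing equations

$$iu_t+u_{xx}+2|u|^2u=0 \qquad\text{(NLS)},\qquad\qquad u_t+u_{xxx}+6|u|^2u_x=0\qquad\text{(mKdV)}.$$

Each of them defines a jointly continuous flow $\mathbb R\times L^2\to L^2$, see [Ts], [HKV]. Throughout, $\|\cdot\|$ is the $L^2$ norm and $\langle f,g\rangle=\int f\bar g$.

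Koch and Tataru [KT] proved that all pure $N$-soliton solutions of these flows are orbitally stable, including those with multiple eigenvalues. These solutions form finite dimensional families. We ask whether stability is special to them or is a property of general solutions. The answer has two parts:

**I. Stability.** Every $L^2$ solution without singular spectral mass is orbitally stable.

**II. Instability.** Every other $L^2$ solution is orbitally unstable.

### 1.1. The Lax operator and the transmission coefficient

The two flows share the spectral problem

$$\psi_x=A_u(z)\psi,\qquad A_u(z)=\begin{pmatrix}-iz&u\\-\bar u&iz\end{pmatrix}. \tag{1.1}$$

Let $a=a[u]$ be the reciprocal of the transmission coefficient. It is conserved, it is holomorphic in the upper half-plane $\mathbb H$, and $|a|\le1$. Its zeros $z_j$, repeated according to multiplicity, are the eigenvalues. The canonical factorization of $a$ reads

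$$-\log|a(z)|=\sum_j\log\Big|\frac{z-\bar z_j}{z-z_j}\Big|+\frac1\pi\int\frac{\operatorname{Im}z}{|z-\xi|^2}\,d\mu(\xi),\qquad d\mu=-\log|a(\xi)|\,d\xi+d\mu_s, \tag{1.2}$$

where $\mu_s\ge 0$ is singular with respect to Lebesgue measure. Set

$$\rho(\xi)^2=-\tfrac2\pi\log|a(\xi)|,\qquad \Sigma[u]=\tfrac2\pi\,\mu_s(\mathbb R).$$

The trace formula of [KT1] splits the mass into solitons, radiation and a singular part:

$$\|u\|^2=4\sum_j\operatorname{Im}z_j+\|\rho\|^2+\Sigma[u]. \tag{1.3}$$

Thus $\Sigma[u]=0$ exactly when $a$ is a Blaschke product times an outer function.

### 1.2. Stability of general solutions

The isospectral set of $u_0$ is
$$\mathcal I(u_0)=\{w\in L^2:\ a[w]=a[u_0]\}.$$
For a multisoliton this is the set of multisolitons with the same eigenvalues. In general it is the analogue on the line of a Liouville torus.

**Definition 1.1.** A state $u_0\in L^2$ is *orbitally stable* if for each $\varepsilon>0$ there is $\delta>0$ such that every solution $v$ with $\|v(0)-u_0\|<\delta$ satisfies
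$$\sup_{t\in\mathbb R}\operatorname{dist}_{L^2}\big(v(t),\mathcal I(u_0)\big)<\varepsilon .$$

**Theorem 1.2.** *Consider either NLS or mKdV, and let $u_0\in L^2(\mathbb R)$.*

*a) If $\Sigma[u_0]=0$, then $u_0$ is orbitally stable.*

*b) If $\Sigma[u_0]>0$, then $u_0$ is not orbitally stable.*

Part a) applies to all multisolitons, all compactly supported data, and all data in $L^1\cap L^2$ for which $a$ has no real zeros. It also applies to infinite-soliton states for which $a$ is a Blaschke product. Since $\Sigma$ is upper semicontinuous (see the proof of Lemma 2.4), the stable states form a dense $G_\delta$ subset of $L^2$.

Part b) is not vacuous. The rogue waves of infinite order belong to $L^2$ [BM], and Bilman, Laurens and Miller [BLM] showed that for them $a$ is a singular inner function. They are therefore unstable. Part b) also shows that stability does not follow from the continuity of the conserved function $a$.

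The state in $\mathcal I(u_0)$ that we compare with $v(t)$ is obtained from $u(t)$ by reinserting finitely many solitons and then running one commuting flow. For pure radiation the proof also gives the following statement.

**Corollary 1.3.** *If $a[u_0]$ is outer, then $\sup_t\big\||\hat v(t)|-|\hat u(t)|\big\|\to0$ as $v(0)\to u_0$ in $L^2$.*

To compare with earlier work, we recall that $L^2$ stability of one soliton is due to Mizumachi and Pelinovsky [MP]. Multisolitons with simple eigenvalues were treated by Contreras and Pelinovsky [CP], and all multisolitons in [KT]. Killip and Vişan [KV] proved stability of KdV multisolitons by concentration compactness, and [BKV] proves asymptotic stability in $L^2$ for Benjamin–Ono multisolitons. In these results the reference solution has finitely many solitons and no radiation, and the argument uses coercive conserved quantities or proximity to a finite dimensional family.

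Solutions with radiation have been described as $t\to\infty$ for weighted data [ZM], [BJM]. For defocusing NLS, Chen [Ch] recently obtained $L^2$ asymptotics for all $L^2$ data up to a phase, and showed that the classical fixed-profile asymptotics can fail. Such results describe one solution at a time. Stability requires uniformity over perturbations that are small only in $L^2$, and it requires an exactly isospectral state with the perturbed phases. We know of no earlier orbital stability theorem for general solutions of these equations on the line.

Theorem 1.2 is qualitative and is stated in $L^2$. For multisolitons, [KT] gives more, namely a Lipschitz bound in every $H^s$ with $s>-\frac12$. We do not obtain a rate.

### 1.3. An outline of the paper

*1. The scattering transform.* Section 2 collects facts about Jost functions for $L^2$ potentials.

*2. The radiation.* Section 3 shows that at large times the radiation of a perturbed solution has amplitude $\rho$ and a phase which is almost constant on the frequency scale $t^{-1/2}$. We do not compute this phase.

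*3. Commuting flows.* Section 4 constructs isospectral flows which act like Fourier multipliers on states of small amplitude, however large their mass. These realize any slowly varying change of phase. This is the main new estimate.

*4. The solitons.* Section 5 locates the solitons and restores their eigenvalues by a degree argument.

*5. Stability and instability.* Sections 6 and 7 prove the two parts of Theorem 1.2.

Several tools are borrowed. Flows generated by $\log a$ underlie [HKV]. Boundary values for square summable potentials are treated in $SU(2)$ nonlinear Fourier analysis, see [AMT]. The uniqueness argument in Lemma 3.1 is the one behind continuity of spectral factorization [Ba]. Testing against wave packets is in the spirit of [IT], and the contour deformation in Lemma 5.3 is in the spirit of [MM]. For Hardy space theory we refer to [Ga].

## 2. An overview of the scattering transform

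Convergence in measure always means convergence in measure on bounded sets.

### 2.1. Jost functions

For $z\in\mathbb H$ write the Jost solutions of (1.1) as $\psi_l=e^{-izx}m_l$ and $\psi_r=e^{izx}m_r$, where $m_l\to e_1$ as $x\to-\infty$ and $m_r\to e_2$ as $x\to+\infty$. The matrix $M=M[u]=(m_l,m_r)$ satisfies

$$M_x=A_uM+izM\sigma_3,\qquad \det M=a,\qquad \sigma_3=\operatorname{diag}(1,-1),$$

and $m_l\to ae_1$ as $x\to+\infty$.

**Lemma 2.1.** *Let $u,v\in L^2$ and $y=\operatorname{Im}z>0$. Then*

$$\partial_x|m_l|^2=-4y|m_{l,2}|^2,\qquad |a|\le|m_l|\le1,\qquad \int|m_{l,2}|^2dx\le\frac1{4y}, \tag{2.1}$$

$$|m_l[u]-m_l[v]|\le y^{-1/2}\|u-v\|, \tag{2.2}$$

*and symmetrically for $m_r$. For almost every real $\xi$ the boundary values satisfy*

$$|m_l|=|m_r|=1,\qquad m_r^*m_l=b(\xi)e^{2i\xi x},\qquad |a|^2+|b|^2=1. \tag{2.3}$$

*If $u_n\to u$ in $L^2$, then $a[u_n]\to a[u]$ and $b[u_n]\to b[u]$ in measure on $\mathbb R$.*

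*Proof.* The identity in (2.1) is a direct computation, and the bounds follow from it.

For (2.2), take $u,v$ compactly supported. Solve the adjoint of the equation for $m_l[u]$ backwards from a unit vector at $x$. The solution $k$ satisfies $|k|\le1$ and $4y\int_{-\infty}^x|k_2|^2\le1$. The pairing of $k$ with $m_l[u]-m_l[v]$ at $x$ is at most
$$\int_{-\infty}^x|u-v|\big(|m_{l,2}[v]|+|k_2|\big)\le y^{-1/2}\|u-v\|.$$
The general case follows by density.

For real $\xi$ the propagator of (1.1) is unitary. Hence $\psi_r^*\psi_l$ and $|m_l|$ do not depend on $x$. For every $x_0$ we have
$$|m_l|\ge|m_{l,1}(x_0,\xi)|=|a[u1_{x<x_0}](\xi)|.$$
By (1.3) the logarithm of the right side tends to $0$ in $L^1$ as $x_0\to-\infty$. This gives (2.3).

Finally, if $u_n\to u$, then (2.2) shows that the boundary values of $M[u_n](0,\cdot)$ converge weakly in $L^2(d\xi/(1+\xi^2))$. All columns, including the limits, are unit vectors. So the convergence is strong. ∎

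Let $P$ be a monic polynomial with roots in $\mathbb H$ that divides $a$. Then
$$\psi_l\equiv\gamma\,\psi_r\pmod P$$
for a function $\gamma(z)$ which is holomorphic and nonzero near the roots of $P$. We call $\gamma$ the *norming data*.

Put $\Omega(z)=4z^2$ for NLS and $\Omega(z)=8z^3$ for mKdV. Along the flow,

$$a(t)=a(0),\qquad b(t)=e^{it\Omega}b(0),\qquad \gamma(t)=e^{it\Omega(z)}\gamma(0). \tag{2.4}$$

This is classical for Schwartz data [FT] and extends to $L^2$ by continuity. The last formula will be needed only at simple eigenvalues. Apart from the model solution in Lemma 3.1, we use only (2.4) and the continuity of the flow.

**Lemma 2.2.** *Let $f_n\rightharpoonup\phi$ weakly in $L^2$. Along a subsequence,*
$$M[f_n]\to M[\phi]\operatorname{diag}(c_l,c_r),\qquad a[f_n]\to c_lc_r\,a[\phi],$$
*locally uniformly, where $c_l(z)$ and $c_r(z)$ are holomorphic and bounded by $1$.*

*Proof.* The functions $m_l[f_n]$ are bounded and locally equicontinuous. Any limit $m$ is a bounded solution of the equation for $m_l[\phi]$. The determinant $\det(m,m_l[\phi])=Ce^{2izx}$ is bounded as $x\to-\infty$, so $C=0$. The same argument applies to $m_r$. ∎

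### 2.2. Soliton addition and removal

We use the following result of [KT, Sections 3–6]. Write $P^*(z)=\overline{P(\bar z)}$.

**Lemma 2.3.** *Let $P$ be monic with roots in $\mathbb H$. Let $r\in L^2$ with $a[r]\ne0$ at these roots, and let $\gamma$ be holomorphic and nonzero near them. There is a state $B_+(r,P,\gamma)\in L^2$, depending continuously on $P$, with*
$$a=a[r]\,P/P^*,\qquad b=b[r],\qquad\text{and norming data }\gamma \text{ modulo }P.$$
*Every $u\in L^2$ for which $a[u]/P$ is holomorphic and nonzero at the roots of $P$ has this form.*

The coefficient $b$ is unchanged because the Bäcklund transform multiplies $M$ on the left by a rational matrix which is unitary on $\mathbb R$.

### 2.3. Continuity near the real axis

**Lemma 2.4.** *Let $v_n\to u$ in $L^2$ with $\Sigma[u]=0$, and let $\eta_n\downarrow0$. Then*
$$\log|a[v_n](\cdot+i\eta_n)|\to\log|a[u]|\quad\text{in }L^1(\mathbb R).$$

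*Proof.* The first two terms on the right of (1.3) are lower semicontinuous, by the theorems of Hurwitz and Fatou. So $\Sigma$ is upper semicontinuous. Since $\Sigma[u]=0$, all three terms converge along $v_n$.

It follows that $\log|a[v_n]|\to\log|a[u]|$ in $L^1(\mathbb R)$ and that the singular measures tend to zero in mass. It also follows that $\sum_j\min(\eta_n,\operatorname{Im}z_j^n)\to0$, where $z_j^n$ are the eigenvalues of $v_n$. On the line $\operatorname{Im}z=\eta$, the $j$-th term of (1.2) has integral $2\pi\min(\eta,\operatorname{Im}z_j)$. The claim now follows from (1.2). ∎

## 3. The structure of the radiation

We use the unitary Fourier transform
$$\hat f(\xi)=\pi^{-1/2}\int e^{2i\xi x}f(x)\,dx,$$
and write $p(D)$ for the multiplier with symbol $p(\xi)$.

### 3.1. The local model

**Lemma 3.1.** *Let $\kappa\in\mathbb R\setminus\{0\}$ and $|\beta|<1$. Let $q_n\in L^2$ converge weakly in $L^2_{loc}$ to $q$, and suppose that*
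$$b[q_n](\zeta)\to\beta e^{i\kappa\zeta^2}\ \text{ in measure},\qquad |a[q_n](i)|^2\to1-|\beta|^2 .$$
*Then*
$$q(s)=ce^{is^2/\kappa},\qquad |\kappa|\,|c|^2=-\tfrac1\pi\log(1-|\beta|^2).$$

*Proof.* We first show that $\kappa$ and $\beta$ determine $q$ up to a constant phase. Along a subsequence, $M[q_n](s,\zeta)$ converges locally uniformly to a bounded solution $M$ of
$$M_s=A_qM+i\zeta M\sigma_3.$$
The boundary values converge weakly. By (2.3) and lower semicontinuity,

$$M^*M\le W:=\begin{pmatrix}1&\bar\beta e^{-i(\kappa\zeta^2+2s\zeta)}\\ \beta e^{i(\kappa\zeta^2+2s\zeta)}&1\end{pmatrix}\quad\text{a.e. on }\mathbb R .$$

Hence $|\det M|^2\le1-|\beta|^2$ in $\mathbb H$, with equality at $\zeta=i$. So $\det M$ is a nonzero constant, $M^{-1}$ is bounded, and $M^*M=W$.

Let $(q',M')$ be a second such limit. The matrix $U=M'M^{-1}$ and its inverse are bounded and holomorphic in $\zeta$, with unitary boundary values. Therefore $U=U(s)$ is independent of $\zeta$ and unitary. It satisfies
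$$U_s=A_{q'}(\zeta)U-UA_q(\zeta).$$
The coefficient of $\zeta$ shows that $U$ is diagonal. The diagonal entries of the equation then show that $U$ is constant, and the off-diagonal entries give $q'=(U_{11}/U_{22})\,q$.

It remains to compute one example. If $\beta=0$, take $q_n=0$. Otherwise let $u$ be a Schwartz solution of NLS such that $a$ has no zeros in $\overline{\mathbb H}$ and $b(0)=\beta$ at time zero. It exists by classical inverse scattering [FT]. The Zakharov–Manakov asymptotics ([ZM], proved in [BJM, Theorem 1.1]) give
$$u(t,x)=\frac{\rho(0)}{2|t|^{1/2}}\,e^{ix^2/4t+i\alpha(t)}+o(|t|^{-1/2}),\qquad |x|\lesssim|t|^{1/2},\quad t\to\pm\infty,$$
with $\alpha(t)$ real. Let $|t_n|\to\infty$, with $t_n$ of the same sign as $\kappa$, and put $\lambda_n^2=4t_n/\kappa$. The functions $q_n(s)=\lambda_nu(t_n,\lambda_ns)$ satisfy the hypotheses, and their limits have the stated form. ∎

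### 3.2. Amplitude and phase

In this subsection $t_n\to\infty$, $\lambda_n=t_n^{1/2}$, and $f_n\in L^2$ satisfies

$$a[f_n]=a[v_n],\qquad b[f_n]=e^{it_n\Omega}b[v_n],\qquad v_n\to u\ \text{ in }L^2,\qquad \Sigma[u]=0. \tag{3.1}$$

The function $\rho$ is that of $u$. Fix an even function $\varphi\ge0$ in $C_c^\infty(-1,1)$ with integral one, and set
$$\varphi_n=\lambda_n\varphi(\lambda_n\,\cdot),\qquad F_n=e^{it_n\Omega}\hat f_n,\qquad \tilde F_n=F_n*\varphi_n .$$

**Proposition 3.2.** *Along a subsequence, and for every $R>0$,*
$$|\tilde F_n(\xi)|\to\rho(\xi),\qquad \sup_{|\zeta|\le R}\big|\tilde F_n(\xi+\zeta/\lambda_n)-\tilde F_n(\xi)\big|\to0$$
*in measure with respect to $\xi$.*

*Proof.* Fix $\xi$ with $\kappa:=\Omega''(\xi)/2\ne0$. Put $x_n=-t_n\Omega'(\xi)/2$ and
$$q_n^\xi(s)=\lambda_ne^{2i\xi\lambda_ns}f_n(x_n+\lambda_ns).$$
Write $z=\xi+\zeta/\lambda_n$ and $\Theta_n(z)=t_n\Omega(z)+2zx_n$. The symmetries of (1.1) give

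$$a[q_n^\xi](\zeta)=a[v_n](z),\qquad b[q_n^\xi](\zeta)=e^{i\Theta_n(z)}b[v_n](z),\qquad F_n(z)=e^{i\Theta_n(z)}\,\widehat{q_n^\xi}(\zeta).$$

Moreover $\Theta_n(z)-\Theta_n(\xi)\to\kappa\zeta^2$ in $C^\infty_{loc}$.

Use Lemma 2.1, the continuity of translations in $L^1_{loc}$, and Lemma 2.4. Along a subsequence, almost every $\xi$ satisfies
$$b[v_n](\xi+\cdot/\lambda_n)\to b[u](\xi)\ \text{ in }L^1_{loc},\qquad |a[v_n](\xi+i/\lambda_n)|\to|a[u](\xi)|>0 .$$

Fix such a $\xi$, and consider any further subsequence on which
$$N_n(\xi)=\int\frac{|q_n^\xi(s)|^2}{1+s^2}\,ds$$
is bounded. We may extract again so that $e^{i\Theta_n(\xi)}$ converges and $q_n^\xi$ converges weakly. By Lemma 3.1 the limit is $ce^{is^2/\kappa}$ with $|\kappa||c|^2=\rho(\xi)^2$. Its Fourier transform is $e^{-i\kappa\zeta^2}$ times a constant of modulus $\rho(\xi)$. Hence $F_n(\xi+\cdot/\lambda_n)$ converges in distributions to a constant of modulus $\rho(\xi)$. Both asserted limits therefore hold at $\xi$ along any subsequence on which $N_n(\xi)$ is bounded.

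Let $K$ be a compact interval on which $\Omega''\ne0$. The change of variables $\xi\mapsto x_n$ gives
$$\int_KN_n\,d\xi\le C_K\|f_n\|^2.$$
So $\{\xi\in K:N_n(\xi)>L\}$ has measure $O(1/L)$. Apply dominated convergence on its complement and then let $L\to\infty$. ∎

### 3.3. Test functions

Let $\alpha_n=\tilde F_n/|\tilde F_n|$, with $\alpha_n=1$ where $\tilde F_n=0$, and let $\omega_n=\alpha_n*\varphi_n$. Then
$$|\omega_n|\le1,\qquad |\partial^k\omega_n|\le C_k\lambda_n^k,\qquad \omega_n-\alpha_n\to0\ \text{ in measure on }\{\rho>0\}.$$

Denote by $S_nG$ the function with Fourier transform $e^{-it_n\Omega}G$. For real $\chi\in C_c^\infty$ we have

$$\langle f_n,S_n(\chi\omega_n)\rangle=\int\chi|\tilde F_n|+o(1)\longrightarrow\int\chi\rho . \tag{3.2}$$

Here we moved the convolution onto $F_n$. We then used that $|\tilde F_n|$ is bounded in $L^2$ and converges in measure.

Suppose now that $G_n$ is supported in a fixed compact set on which $\Omega''\ne0$, and that $|\partial^kG_n|\le C\lambda_n^k$ for $k\le2$. Then

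$$\|S_nG_n\|_{L^\infty}\lesssim\lambda_n^{-1}. \tag{3.3}$$

Indeed, the frequencies within distance $\lambda_n^{-1}$ of a stationary point contribute $O(\lambda_n^{-1})$. At distance $d\ge\lambda_n^{-1}$, two integrations by parts gain a factor $(\lambda_nd)^{-2}$.

## 4. Commuting flows which act as Fourier multipliers

Let $E\subset\mathbb R$ be compact and $y>0$. Let $\vartheta$ be a real measurable function supported in $E$, with $|\vartheta|\le\pi$. Put

$$p(z)=\frac1\pi\int\frac{y\,\vartheta(\xi)}{(z-\xi)^2+y^2}\,d\xi . \tag{4.1}$$

On the real line, $p$ is the Poisson average of $\vartheta$ at height $y$.

**Proposition 4.1.** *Let $w_0\in L^2$ satisfy $|a[w_0]|\ge1/L$ on $E+iy$. There is a $C^1$ path $\tau\mapsto w_\tau\in L^2$ with*
$$a[w_\tau]=a[w_0],\qquad b[w_\tau]=e^{-i\tau p}b[w_0],$$
*along which the norming data at all eigenvalues are multiplied by $e^{-i\tau p(z)}$. For every $g\in L^2\cap L^\infty$,*

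$$\big|\langle\partial_\tau w_\tau-ip(D)w_\tau,\,g\rangle\big|\le CL|E|^{1/2}\,\|w_0\|\,\frac{\|g\|_{L^\infty}}{y}, \tag{4.2}$$

*where $C$ is an absolute constant.*

Note that no pointwise smallness is required of $w_\tau$ itself.

*Proof.* For a state $w$ and $\zeta=\xi+iy$ with $\xi\in E$, let $\mathcal R=M\sigma_3M^{-1}$. Then $\mathcal R_x=[A_w(\zeta),\mathcal R]$, and $\mathcal R\to\sigma_3$ as $|x|\to\infty$. In components,

$$\mathcal R_{11}=1+\frac{2m_{l,2}m_{r,1}}{a}, \tag{4.3}$$

$$\mathcal R_{12}(x)=2\int_0^\infty e^{2i\zeta s}(w\mathcal R_{11})(x+s)\,ds,\qquad \mathcal R_{21}(x)=-2\int_0^\infty e^{2i\zeta s}(\bar w\mathcal R_{11})(x-s)\,ds. \tag{4.4}$$

We define the flow by

$$\partial_\tau w=\frac i{2\pi}\int\vartheta(\xi)\,\big(\mathcal R_{12}-\overline{\mathcal R_{21}}\big)(x,\xi+iy)\,d\xi. \tag{4.5}$$

By (2.2), (4.3) and (4.4), the right side is bounded and Lipschitz in $L^2$ on bounded sets of states with $|a|\ge1/(2L)$ on $E+iy$. So (4.5) has a local solution.

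*The scattering data.* For $z\notin E\pm iy$ set
$$\mathcal B(x,z)=\frac1{4\pi}\int\vartheta(\xi)\Big(\frac{\mathcal R(x,\zeta)}{z-\zeta}-\frac{\mathcal R(x,\zeta)^*}{z-\bar\zeta}\Big)d\xi .$$
We have $A_w(\zeta)-A_w(z)=i(z-\zeta)\sigma_3$ and $A_w(\zeta)^*=-A_w(\bar\zeta)$. These identities show that (4.5) is equivalent to
$$\partial_\tau A_w(z)=\mathcal B_x+[\mathcal B,A_w(z)].$$
Hence $\partial_\tau\psi-\mathcal B\psi$ solves (1.1) whenever $\psi$ does. Since $\mathcal B\to\frac i2p(z)\sigma_3$ as $|x|\to\infty$, the normalization of the Jost solutions gives
$$\partial_\tau M=\mathcal BM-\tfrac i2\,p\,M\sigma_3 .$$

The matrix $\mathcal B$ is traceless, so $a$ is constant. By (1.3) the mass is constant too, and the solution is global. The matrix $\mathcal B$ is holomorphic near the real axis and skew-Hermitian on it. This gives the formula for $b$. It is also holomorphic near every eigenvalue, which gives the formula for the norming data.

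*The estimate.* If $\mathcal R_{11}$ is replaced by $1$ in (4.4), the right side of (4.5) becomes exactly $ip(D)w$. The left side of (4.2) is therefore bounded by two terms of the form
$$C\int\!\!\int_E|w(x)|\,|\mathcal R_{11}(x,\xi+iy)-1|\,|G(x,\xi)|\,d\xi\,dx,$$
where
$$G(x,\xi)=\int_0^\infty e^{\pm2i\xi s-2ys}\,\bar g(x\mp s)\,ds .$$
Plancherel's theorem in $\xi$ gives, for every $x$,
$$\int|G(x,\xi)|^2d\xi\le\frac{\pi}{4y}\|g\|_{L^\infty}^2.$$
By (4.3) and (2.1),
$$\int\!\!\int_E|\mathcal R_{11}-1|^2\,d\xi\,dx\le\frac{L^2|E|}{y}.$$
Apply Cauchy–Schwarz first in $\xi$ and then in $x$ to obtain (4.2). ∎

## 5. The structure of the solitons

### 5.1. Locating and moving eigenvalues

In this subsection $f_n$ is bounded in $L^2$, $a[f_n]\to a_0$ locally uniformly in $\mathbb H$, and $Z$ is a finite set of zeros of $a_0$. The limit $a_0$ is not identically zero, by (2.2).

**Lemma 5.1.** *Along a subsequence there are finitely many positions $x_n^k$, with $|x_n^k-x_n^{k'}|\to\infty$ for $k\ne k'$, and weak limits*
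$$f_n(x_n^k+\cdot)\rightharpoonup\phi^k,$$
*such that $\prod_ka[\phi^k]$ and $a_0$ vanish to the same order at each point of $Z$.*

*Proof.* Surround the points of $Z$ by small disjoint closed discs containing no other zeros of $a_0$. Let $\mathcal C$ be the union of their boundaries. For large $n$ we have $|m_l[f_n]|\ge|a[f_n]|\ge c>0$ on $\mathcal C$.

By (2.1) and the mean value property,
$$\int\sup_{\mathcal C}|m_{l,2}|^2dx\le C.$$
Also $m_l$ is uniformly Hölder continuous in $x$. Hence the set
$$X_n=\{x:\ \sup_{\mathcal C}|m_{l,2}[f_n]|\ge c/2\}$$
is covered by a bounded number of unit intervals. Along a subsequence it stays within a bounded distance of finitely many mutually diverging positions $x_n^k$. We extract again so that the weak limits $\phi^k$ exist and Lemma 2.2 applies at each position.

For $x\notin X_n$ the function $m_{l,1}(x,\cdot)$ has no zeros on $\mathcal C$. So its number of zeros in each disc is locally constant in $x$ outside $X_n$. This number is $0$ near $x=-\infty$. Near $x=+\infty$ it is the number of zeros of $a_0$ in the disc.

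By Lemma 2.2,
$$m_{l,1}[f_n](x_n^k\pm R,\cdot)\to c_l^k\,m_{l,1}[\phi^k](\pm R,\cdot).$$
As $R\to\infty$, the last factor tends to $a[\phi^k]$ for the plus sign and to $1$ for the minus sign. Thus the number of zeros jumps across $x_n^k$ by the number of zeros of $a[\phi^k]$ in the disc. Since $a[\phi^k]$ divides $a_0$, these zeros lie at the center. ∎

**Lemma 5.2.** *Along a subsequence there are $\tilde f_n$ with $\|\tilde f_n-f_n\|\to0$, such that $a[\tilde f_n]$ and $a_0$ vanish to the same order at each point of $Z$.*

*Proof.* List the points of $Z$ with multiplicity as $\mathbf z=(z_1,\dots,z_N)$, and distribute them among the profiles $\phi^k$ according to Lemma 5.1. For $\boldsymbol\zeta\in\mathbb C^N$ near $\mathbf z$, Lemma 2.3 gives continuous families $\phi^k_{\boldsymbol\zeta}$, with $\phi^k_{\mathbf z}=\phi^k$, in which each $z_j$ has been moved to $\zeta_j$. Put
$$f_{n,\boldsymbol\zeta}=f_n+\sum_k(\phi^k_{\boldsymbol\zeta}-\phi^k)(\cdot-x_n^k).$$
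We claim that, uniformly in $\boldsymbol\zeta$ and on $\mathcal C$,

$$a[f_{n,\boldsymbol\zeta}]\to a_0\prod_k\frac{a[\phi^k_{\boldsymbol\zeta}]}{a[\phi^k]} . \tag{5.1}$$

By (2.2) it suffices to consider the effect of adding $h(\cdot-x_n^k)$ for one $k$ and a fixed compactly supported $h$. This does not change $m_l$ to the left of the support, nor $m_r$ to the right of it. So the factors $c_l,c_r$ in Lemma 2.2 are unchanged, and the limit of $a$ is multiplied by $a[\phi^k+h]/a[\phi^k]$. The weak limits at the other positions are not affected. This proves (5.1).

The zeros of the right side of (5.1) in the discs are exactly the $\zeta_j$. For each disc, with center $z_*$ and multiplicity $m$, form the power sums
$$\sum(z-z_*)^l,\qquad 1\le l\le m,$$
over the zeros $z$ of $a[f_{n,\boldsymbol\zeta}]$ in that disc. Together these define a continuous map from a neighborhood of $\mathbf z$ into $\mathbb C^N$.

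As $n\to\infty$ this map converges uniformly to a polynomial map with an isolated zero at $\mathbf z$. Such a zero has positive local degree. So the $n$-th map vanishes at some $\boldsymbol\zeta_n\to\mathbf z$. Take $\tilde f_n=f_{n,\boldsymbol\zeta_n}$. ∎

### 5.2. Boundary values of local limits

**Lemma 5.3.** *Let $t_n\to\infty$, and let $p_n$ be real with $\|p_n'\|_{L^\infty}=o(t_n)$. Suppose that $a[f_n]\to a_0\not\equiv0$ locally uniformly in $\mathbb H$ and in measure on $\mathbb R$, and that*
$$e^{-i(t_n\Omega+p_n)}b[f_n]\to b_0\quad\text{in measure}.$$
*Let $x_n$ be such that*
$$\frac{t_n\Omega(\xi)+2\xi x_n}{t_n+|x_n|}\to\Theta(\xi),\qquad M[f_n](x_n,\cdot)\to M .$$
*Then almost everywhere on $\mathbb R$,*
$$M^*M=\begin{cases}\operatorname{diag}(|a_0|^2,1)&\text{where }\Theta'>0,\\ \operatorname{diag}(1,|a_0|^2)&\text{where }\Theta'<0.\end{cases}$$

Since $\deg\Omega\ge2$, the polynomial $\Theta'$ is not identically zero.

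*Proof.* Write $m^\perp=(\bar m_2,-\bar m_1)$. By (2.3), on the real line,

$$m_l=b[f_n]e^{2i\xi x_n}\,m_r+a[f_n]\,m_r^\perp. \tag{5.2}$$

We claim that the first term tends weakly to zero on $\{\Theta'>0\}$. After approximating $b_0$ by smooth functions, it suffices to show that
$$\int\chi\,e^{ip_n}e^{i\Theta_n}m_r\,d\xi\to0,\qquad \Theta_n=t_n\Omega+2\xi x_n,\quad\chi\in C_c^\infty(\{\Theta'>0\}).$$

Extend $\chi e^{ip_n}$ to $\mathbb H$ as $\chi(\xi)e^{ip_n(\xi)}\varsigma(y)$, where $\varsigma$ is a fixed cutoff to small $y$. On the support of this extension $|e^{i\Theta_n}|\le e^{-ct_ny}$, and $m_r$ is bounded and holomorphic. By Stokes' theorem the integral is $O\big((1+\|p_n'\|_{L^\infty})/t_n\big)$. This proves the claim.

Passing to the weak limit in (5.2), the columns of $M$ satisfy $m_l=a_0m_r^\perp$ on $\{\Theta'>0\}$. Since $\det M=a_0\ne0$ almost everywhere, we get $|m_r|=1$. This is the first case. The second follows by exchanging the columns. ∎

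## 6. The stability result

*Proof of Theorem 1.2 a).* Let $a_0,b_0,\rho$ be the data of $u_0$, and let $u$ be its evolution. Let $v_n$ be solutions with $v_n(0)\to u_0$, let $t_n\in\mathbb R$, and put $f_n=v_n(t_n)$. It suffices to show that
$$\liminf_n\operatorname{dist}(f_n,\mathcal I(u_0))=0.$$

If $t_n$ has a bounded subsequence, this follows from the continuity of the flow. Otherwise, replacing $\Omega$ by $-\Omega$ if necessary, we may assume $t_n\to+\infty$. We pass to subsequences freely. Fix $0<\varepsilon<1$. Constants in $O(\varepsilon)$ depend only on $\|u_0\|$.

**Step 1. Choosing the solitons.** Apply Lemma 5.2 to an increasing sequence of finite sets of zeros, and diagonalize. We obtain $\tilde f_n$ with $\|\tilde f_n-f_n\|\to0$, and monic polynomials $P_n$ dividing $a[\tilde f_n]$. The roots of $P_n$ are zeros of $a_0$, with their full multiplicities. Every zero of $a_0$ is a root of $P_n$ for large $n$.

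Let $\gamma_n$ be the norming data of $\tilde f_n$ modulo $P_n$. By Lemma 2.3, applied to $u(t_n)$, there is $f_n'$ with
$$a[f_n']=a_0,\qquad b[f_n']=e^{it_n\Omega}b_0,\qquad\text{and norming data }\gamma_n\text{ modulo }P_n .$$

**Step 2. Matching the radiation.** Both $f_n$ and $f_n'$ satisfy (3.1) with limit $u_0$. Let $\alpha_n,\omega_n$ and $\alpha_n',\omega_n'$ be the corresponding functions from Section 3.3.

Choose a real $\chi\in C_c^\infty(\{\Omega''\ne0\})$ with $\|\chi-\rho\|\le\varepsilon$. The compact sets
$$E_L=\{|\xi|\le L:\ |a_0(\xi+iy)|\ge1/L\ \text{ for all }y>0\}$$
exhaust $\mathbb R$ up to a null set. Indeed, almost every vertical ray contains no zero of $a_0$, and $a_0$ has nonzero limits at both of its ends. Fix $E=E_L$ with $\|\rho\|_{L^2(\mathbb R\setminus E)}\le\varepsilon$.

Choose $\Lambda_n\to\infty$ so slowly that $\Lambda_n/\lambda_n\to0$ and that Proposition 3.2 holds for both sequences with $R=\Lambda_n$. Divide $\mathbb R$ into intervals of length $\Lambda_n/\lambda_n$. On each interval let $\theta_n\in(-\pi,\pi]$ be the argument of $\alpha_n\overline{\alpha_n'}$ at the left endpoint. Then
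$$e^{i\theta_n}-\alpha_n\overline{\alpha_n'}\to0\quad\text{in measure on }\{\rho>0\}.$$

Define $p_n$ by (4.1), with
$$\vartheta_n=1_E\,\theta_n,\qquad y_n=\Lambda_n^{1/2}/\lambda_n .$$
Since $y_n$ is much smaller than the step length and $E$ is fixed, $p_n-\vartheta_n\to0$ in $L^2$. Consequently

$$e^{ip_n}\omega_n'-\omega_n\to0\quad\text{in measure on }E\cap\{\rho>0\}. \tag{6.1}$$

Run the flow of Proposition 4.1 from $f_n'$. Call it $w_{n,\tau}$, and put $w_n=w_{n,1}\in\mathcal I(u_0)$. We test it against
$$g_{n,\tau}=S_n(\chi e^{i\tau p_n}\omega_n'),\qquad g_n=g_{n,1}.$$
We have $|\partial^kp_n|\lesssim y_n^{-k}\le\lambda_n^k$. So (3.3) gives $\|g_{n,\tau}\|_{L^\infty}\lesssim\lambda_n^{-1}$ for $0\le\tau\le1$. Since $\partial_\tau g_{n,\tau}=ip_n(D)g_{n,\tau}$, estimate (4.2) yields
$$\Big|\frac d{d\tau}\langle w_{n,\tau},g_{n,\tau}\rangle\Big|\lesssim\frac1{y_n\lambda_n}=\Lambda_n^{-1/2}\to0 .$$

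By (3.2) for $f_n'$, it follows that $\langle w_n,g_n\rangle\to\int\chi\rho$. By (6.1),
$$\limsup_n\|g_n-S_n(\chi\omega_n)\|\le4\varepsilon,$$
so (3.2) for $f_n$ applies as well. Altogether, for $h_n=f_n$ and for $h_n=w_n$,

$$\langle h_n,g_n\rangle=\|\rho\|^2+O(\varepsilon)+o(1),\qquad\|g_n\|\le\|\rho\|+\varepsilon,\qquad\|g_n\|_{L^\infty}\to0. \tag{6.2}$$

**Step 3. The local limits of $f_n$ and $w_n$ agree.** Let $x_n$ be arbitrary, and suppose that
$$f_n(x_n+\cdot)\rightharpoonup\phi,\qquad w_n(x_n+\cdot)\rightharpoonup\phi'.$$
Let $M(x,z)$ and $M'(x,z)$ be limits of $M[f_n](x_n+x,z)$ and $M[w_n](x_n+x,z)$. By (2.2), $M$ is also the limit for $\tilde f_n$. Fix $x$.

Both matrices have determinant $a_0$. Since $\|p_n'\|_{L^\infty}\lesssim1/y_n=o(t_n)$, Lemma 5.3 applies to both sequences. It gives
$$M^*M=M'^*M'\quad\text{a.e. on }\mathbb R.$$

Let $z_*$ be a zero of $a_0$ of order $m$. Modulo $(z-z_*)^m$, the norming data of $\tilde f_n$ are $\gamma_n$ and those of $w_n$ are $e^{-ip_n}\gamma_n$. Hence, at the point $x_n+x$, the rows of $M[\tilde f_n]$ and of $M[w_n]\operatorname{diag}(e^{ip_n},1)$ are all multiples of
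$$\big(\gamma_ne^{2iz(x_n+x)},\ 1\big).$$
It follows that
$$M[w_n]\operatorname{diag}(e^{ip_n},1)\operatorname{adj}M[\tilde f_n]\equiv0\pmod{(z-z_*)^m}.$$
By (4.1), $p_n\to0$ uniformly near $z_*$. So $M'\operatorname{adj}M$ vanishes to order $m$ at $z_*$.

Therefore $M'\operatorname{adj}M$ is divisible in $H^\infty$ by the Blaschke factor of $a_0$. Since $\Sigma[u_0]=0$, the matrix
$$Y=M'M^{-1}=a_0^{-1}M'\operatorname{adj}M$$
is a bounded holomorphic function divided by an outer function. Its boundary values are unitary, so it is a contraction in $\mathbb H$ by Smirnov's maximum principle. As $\det Y=1$, it is unitary throughout $\mathbb H$, and hence constant in $z$.

By (2.2), both $M$ and $M'$ tend to the identity as $z\to i\infty$. So $Y=I$. Thus $M=M'$ for all $x$, and the differential equation gives $\phi=\phi'$.

**Step 4. Counting the mass.** Choose a finite set $Z$ of zeros of $a_0$ which, counted with multiplicity, carries all but $\varepsilon$ of the soliton mass $4\sum_j\operatorname{Im}z_j$. Lemma 5.1, applied to $f_n$, gives positions $x_n^k$ and profiles $\phi^k$. By (1.3),
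$$\sum_k\|\phi^k\|^2\ge4\sum_j\operatorname{Im}z_j-\varepsilon .$$
By Step 3, $w_n$ has the same profiles at these positions. Put
$$T_n=g_n+\sum_k\phi^k(\cdot-x_n^k).$$
Its summands are asymptotically orthogonal, since the positions diverge and $\|g_n\|_{L^\infty}\to0$. For $h_n=f_n$ and for $h_n=w_n$, (6.2) gives
$$\limsup_n\|h_n-T_n\|^2\le\|u_0\|^2-\|\rho\|^2-\sum_k\|\phi^k\|^2+O(\varepsilon)=O(\varepsilon).$$
The last step uses (1.3) and $\Sigma[u_0]=0$. Hence
$$\limsup_n\|f_n-w_n\|^2=O(\varepsilon).$$
Since $\varepsilon$ was arbitrary, part a) follows. ∎

*Proof of Corollary 1.3.* Again it suffices to consider $v_n(0)\to u_0$ and $t_n\to\infty$, and to argue along subsequences. For $f_n=v_n(t_n)$ and $\chi\ge0$, (3.2) gives
$$\liminf_n\int\chi|\hat f_n|\ge\int\chi\rho.$$
Also $\|f_n\|\to\|u_0\|=\|\rho\|$. Letting $\chi\to\rho$ in $L^2$, we get $|\hat f_n|\to\rho$ in $L^2$. The same holds for $f_n=u(t_n)$. ∎

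## 7. Singular spectrum and instability

A small perturbation converts the singular mass into radiation concentrated on a small set of frequencies, or into many small solitons. The next two lemmas show that, once these have separated, they are visible in the spectrum of every nearby state.

Let $a_0,\mu,\rho_0$ denote the data of $u_0$.

**Lemma 7.1.** *Let $w_n\in\mathcal I(u_0)$. Let $\hat g_n$ be supported in a fixed compact set $K$, with $\|g_n\|\le1$ and $\|g_n\|_{L^\infty}\to0$. Then*
$$\limsup_n|\langle w_n,g_n\rangle|\le2\mu(K)^{1/2}.$$

*Proof.* Fix $y>0$ and cover $K$ by disjoint intervals $J$ of length $y$, each meeting $K$. Let $G=1_J(D)g_n$. The multiplier $1_J(D)$ is bounded on $L^4$ and $\|g_n\|_{L^4}\to0$. So Bernstein's inequality gives $\|G\|_{L^\infty}\to0$.

Choose $z\in J+iy$ such that
$$\ell:=-\log|a_0(z)|\le\frac1y\int_J-\log|a_0(\xi+iy)|\,d\xi.$$
For $m=m_l[w_n](\cdot,z)$ put
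$$h=\frac{|m_2|^2}{|m|^2},\qquad k=\frac{m_2\bar m_1}{|m|^2}.$$
Then $|k|^2\le h\le1$, and (2.1) gives $\int h\,dx=\ell/(2y)$. The equation for $m$ yields
$$\bar w_n=(2iz-\partial_x)k+2h\bar w_n+4yhk .$$

Multiply by $G$ and integrate. The last two terms contribute $O(\|G\|_{L^\infty})=o(1)$. Since $\|(2iz+\partial_x)G\|\le2\sqrt2\,y\|G\|$, we obtain
$$|\langle w_n,G\rangle|\le2(y\ell)^{1/2}\|G\|+o(1).$$
Summing over $J$ by Cauchy–Schwarz,
$$\limsup_n|\langle w_n,g_n\rangle|^2\le4\int_{\operatorname{dist}(\xi,K)\le y}-\log|a_0(\xi+iy)|\,d\xi .$$
By (1.2), the measures $-\log|a_0(\xi+iy)|\,d\xi$ converge weakly to $\mu$ as $y\to0$. The lemma follows. ∎

**Lemma 7.2.** *For each $C_1$ there is $c>0$ with the following property. Suppose that*
$$a[\phi](z)=0,\qquad\|\phi\|^2\le C_1\operatorname{Im}z,\qquad\|\tilde\phi-\phi\|^2\le c\operatorname{Im}z.$$
*Then $a[\tilde\phi]$ has a zero within distance $\frac12\operatorname{Im}z$ of $z$.*

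*Proof.* By scaling and modulation we may take $z=i$. Suppose that the claim fails along a sequence with $c\to0$. By (2.2) and normality, $a[\phi]$ and $a[\tilde\phi]$ have a common subsequential limit. It vanishes at $i$. It is not identically zero, since $|a[\phi](iy)-1|\le(C_1/y)^{1/2}$. This contradicts Hurwitz's theorem. ∎

*Proof of Theorem 1.2 b).* Let $\Sigma=\Sigma[u_0]>0$, and suppose that $u_0$ is stable. Fix $\eta>0$ such that

$$4\sum_{\operatorname{Im}z_j\le2\eta}\operatorname{Im}z_j<\Sigma/8 . \tag{7.1}$$

Let $\delta>0$ be small, depending only on $u_0$.

**Step 1. The perturbations.** Approximate $u_0$ by compactly supported states. For these $a$ is entire, so their singular mass is zero. Then use Lemma 2.3 to move finitely many of their eigenvalues slightly.

We obtain $v^k\to u_0$ with $\Sigma[v^k]=0$, such that all but $1/k$ of the soliton mass of $v^k$ is carried by finitely many simple eigenvalues with pairwise distinct speeds
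$$s(z)=-\frac{\operatorname{Im}\Omega(z)}{2\operatorname{Im}z}.$$
Write $\rho_k$ for the radiation amplitude of $v^k$. Fix $t_n\to\infty$. By stability, for each large $k$ there are $w_n\in\mathcal I(u_0)$, depending on $k$, with
$$\|v^k(t_n)-w_n\|\le\delta.$$

**Step 2. Little of the singular mass becomes radiation.** We claim that for every Borel set $H$,

$$\|\rho_k\|_{L^2(H)}\le\sqrt{2\pi}\,\|\rho_0\|_{L^2(H)}+\delta. \tag{7.2}$$

By inner regularity we may assume that $H$ is compact, that $\mu_s(H)=0$, and that $\Omega''\ne0$ on $H$. Let $\chi\in C_c^\infty$ be real and supported in a small neighborhood of $H$.

Apply (3.2) to $f_n=v^k(t_n)$, and apply Lemma 7.1 to $w_n$ and $S_n(\chi\omega_n)/\|\chi\|$. This is allowed by (3.3). We get
$$\int\chi\rho_k\le\big(2\mu(\operatorname{supp}\chi)^{1/2}+\delta\big)\|\chi\| .$$
Let $\chi\to1_H\rho_k$ in $L^2$, with supports shrinking to $H$. Since $\mu(H)=\frac\pi2\|\rho_0\|_{L^2(H)}^2$, this proves (7.2).

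Take $H_k=\{\rho_k>2\rho_0\}$. Since $\rho_k\to\rho_0$ in measure, dominated convergence gives
$$\|\rho_0\|_{L^2(H_k)}\to0,\qquad \|\rho_k\|_{L^2(\mathbb R\setminus H_k)}\to\|\rho_0\|.$$
By (7.2) we conclude that $\limsup_k\|\rho_k\|^2\le\|\rho_0\|^2+\delta^2$.

The eigenvalues of $v^k$ with $\operatorname{Im}z\ge\eta$ remain in a compact set. Indeed, by (2.2) and the Riemann–Lebesgue lemma, $a\to1$ as $|z|\to\infty$ in this half-plane, uniformly on compact subsets of $L^2$. By Hurwitz's theorem, these eigenvalues carry asymptotically at most the soliton mass of $u_0$.

Take $\delta^2\le\Sigma/4$. By (1.3), for one large $k$ the state $v=v^k$ has $\|v\|\le2\|u_0\|$, and it has a finite set $Z$ of simple eigenvalues with distinct speeds such that

$$\operatorname{Im}z\le\eta\ \text{ for }z\in Z,\qquad 4\sum_{z\in Z}\operatorname{Im}z\ge\Sigma/2 . \tag{7.3}$$

**Step 3. The small solitons force eigenvalues of $u_0$.** For $z\in Z$ put $x_n^z=s(z)t_n$. Along a subsequence,
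$$v(t_n,x_n^z+\cdot)\rightharpoonup\phi^z,\qquad w_n(x_n^z+\cdot)\rightharpoonup\tilde\phi^z .$$
The positions diverge from each other. Therefore
$$\sum_z\|\phi^z\|^2\le\|v\|^2,\qquad\sum_z\|\tilde\phi^z-\phi^z\|^2\le\delta^2 .$$

We check that $a[\phi^z](z)=0$. By (2.4), at the point $(x_n^z,z)$ the two columns of $M[v(t_n)]$ are proportional, with a factor of fixed nonzero modulus. In the limit of Lemma 2.2, if $c_l(z)$ or $c_r(z)$ vanished, then both columns would vanish at $z$. The determinant $a[v]$ would then have a double zero, which it does not. So $c_lc_r(z)\ne0$, and $a[\phi^z](z)=0$.

Take $C_1=128\|u_0\|^2/\Sigma$, let $c$ be given by Lemma 7.2, and take $\delta^2\le c\Sigma/32$. By Chebyshev's inequality and (7.3), the hypotheses of Lemma 7.2 hold on a subset of $Z$ with $4\sum\operatorname{Im}z\ge\Sigma/4$. Hence $\prod_za[\tilde\phi^z]$ has zeros $z'$, counted with multiplicity, satisfying

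$$\operatorname{Im}z'\le2\eta,\qquad 4\sum\operatorname{Im}z'\ge\Sigma/8. \tag{7.4}$$

Finally, order the positions from left to right and apply Lemma 2.2 to $w_n$ at each of them. Across $x_n^z$, the limit of $|m_l[w_n]|$ drops from $|c_l^z|$ to $|c_l^z|\,|a[\tilde\phi^z]|$. By (2.1), $|m_l[w_n]|$ decreases monotonically in $x$ from $1$ to $|a_0|$. Therefore
$$|a_0|\le\prod_{z\in Z}|a[\tilde\phi^z]|\quad\text{in }\mathbb H .$$
So the points in (7.4) are zeros of $a_0$, with at least the same multiplicities. This contradicts (7.1). ∎
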